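# Serre Duality, Modified Traces and the Rozansky–Witten Topological Field Theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Modified traces produce three-dimensional field theories from non-semisimple finite ribbon categories, but these theories are defined only on part of the bordism category. We show that Serre duality on a compact holomorphic symplectic manifold $X$, regarded as a modified trace on its derived category, can be integrated over all three-dimensional bordisms. The result is a topological field theory with values in finite-dimensional super vector spaces, with state space $H^*(X,(\Lambda T)^{\otimes g})$ in genus $g$. This proves the existence of the field theory predicted by Rozansky and Witten in 1996. We also construct a three-dimensional topological field theory with values in ordinary rational vector spaces whose algebra of local operators is not semisimple and in which Dehn twists have infinite order. As applications, we realize the Casson–Walker–Lescop invariant through a partition function and obtain modular invariant traces from derived categories.

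## 1. Introduction and summary

Let $\mathcal A$ be a linear ribbon category. A *modified trace* on a tensor ideal of $\mathcal A$ is a cyclic family of linear forms on the endomorphism algebras of its objects that is compatible with partial traces. A unimodular finite ribbon category has a non-degenerate modified trace on its projective objects. Becerra and Woike [BW] integrate this trace over surfaces with boundary and prove that the result is local and invariant under the mapping class group.

One dimension higher, the corresponding goal is a topological field theory in the sense of Atiyah [At]. For semisimple modular categories, this is the Reshetikhin–Turaev construction [Tu]. Without semisimplicity the unit is not projective, and one obtains only partial theories. Either the surfaces must be connected [KL], or the gluing law acquires a factor zero [Ke], or the bordisms must satisfy an admissibility condition [DGP, DGGPR]. This raises the following question: *Can a non-semisimple modified trace be integrated over all three-dimensional bordisms?*

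*The Rozansky–Witten theory.* Physics supplies a candidate. Let $X$ be a compact hyperkähler manifold with holomorphic tangent bundle $T$, and put $\Lambda T=\bigoplus_k\Lambda^kT[-k]$. Rozansky and Witten [RW] predicted that the twisted sigma model with target $X$ is a topological field theory with state spaces $H^*(X,(\Lambda T)^{\otimes g})$.

Several parts of this picture are known. Kapranov [Ka] and Kontsevich [Ko] constructed its weight system $\mathsf{RW}$ for every holomorphic symplectic manifold. Habegger and Thompson [HT] related its partition function to the Le–Murakami–Ohtsuki invariant $\Omega_n$ [LMO]. Murakami and Ohtsuki [MO] extended $\Omega_n$ to a theory satisfying a modified form of the axioms, and Sawon [Sa] explained how $\mathsf{RW}$ turns its state spaces into the predicted ones. Roberts and Willerton [RoW] developed the Lie theory of the derived category of $X$, with the construction of the field theory as a prospective application. A two-dimensional truncation for affine targets is constructed in [BCR]. To our knowledge, the full gluing law, which includes non-separating surfaces, has remained open.

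Our main result establishes it. We write $\mathsf{Bord}_3^X$ for the oriented bordism category with the usual signature extension, and with framed lines colored by complexes of coherent sheaves on $X$. No connectivity, admissibility or homological condition is imposed.

**Theorem 3.6.** *Let $X$ be a compact connected complex manifold of dimension $2n>0$ with a holomorphic symplectic form. There is a symmetric monoidal functor $Z_X$ from $\mathsf{Bord}_3^X$ to finite-dimensional complex super vector spaces with the following properties.*

1. *For a connected surface $\Sigma$ of genus $g$ with points colored by $E_1,\dots,E_m$,*
$$Z_X(\Sigma)=H^*\big(X,(\Lambda T)^{\otimes g}\otimes E_1\otimes\dots\otimes E_m\big).$$
*The algebra $Z_X(S^2)$ is $A=H^*(X,\mathcal O)$.*
2. *There are even units $c,\delta\in A$ and a Frobenius form $\epsilon$ on $A$ such that, for a closed connected manifold $M$ with weight $s$,*
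$$Z_X(M,s)=\epsilon\big(\delta^s\,c^{\,b_1(M)}\,\mathsf{RW}(\Omega_n(M))\big).$$

We do not construct an extension of $Z_X$ to manifolds with corners.

*Serre duality as a modified trace.* As in [HT, Sa], we apply $\mathsf{RW}$ to the Kontsevich integral of a surgery diagram. The new ingredient is a *cutting identity* (Proposition 3.3). It says that a $0$-framed surgery circle around a strand colored by $E$ acts as
$$\sum_i\big(E\xrightarrow{\,f_i\,}\mathcal O\xrightarrow{\,v_i\,}E\big),$$
where $(v_i)$ and $(f_i)$ are dual bases for a suitably normalized Serre pairing.

The identity is modeled on the one for projective objects in [DGP, DGGPR]. Here it holds for every object, including the unit, and this is why admissibility is not needed. We prove it by showing that both sides come from cointegrals of one Hopf algebra. The Lie-theoretic view of Serre duality behind this argument goes back to Markarian [Ma].

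*A non-semisimple theory with values in ordinary vector spaces.* The state spaces of $Z_X$ have odd parts, so one may ask whether these are necessary for non-semisimplicity. Sawin [Sw] showed that an indecomposable field theory is either *simple*, meaning that the sphere has a one-dimensional state space, or *nilpotent*. We know of no earlier nilpotent theory above dimension two with values in ordinary vector spaces of characteristic zero. The following one is suggested by the Rozansky–Witten theory of a torus modulo $\pm1$.

Throughout, $|C|$ denotes the order of a group $C$ if it is finite, and zero otherwise. For $a\in H^1(M;\mathbb Z/2)$, we write $\mathbb Z_a$ for the associated sign local system.

**Theorem 4.3.** *There is a symmetric monoidal functor $Z$ from the oriented three-dimensional bordism category to finite-dimensional rational vector spaces such that*
$$Z(M)=2\sum_{0\neq a\in H^1(M;\mathbb Z/2)}|H_1(M;\mathbb Z_a)|^2$$
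*for closed connected $M$. The algebra $Z(S^2)$ is $\mathbb Q[x]/(x^2)$, and the Dehn twist about every essential simple closed curve acts with infinite order.*

Section 5 contains the applications to the Casson–Walker–Lescop invariant and to modular invariant traces.

## 2. Preliminaries

We fix $X$ as in Theorem 3.6, with symplectic form $\omega$. Functors on sheaves are derived, and the Koszul sign rule is understood.

### 2.1 The derived category

Let $\mathcal D$ have the objects of $D^b_{\mathrm{coh}}(X)$ and the morphism spaces
$$\operatorname{Hom}(E,F)=\bigoplus_q\operatorname{Ext}^q(E,F).$$
These are finite-dimensional super vector spaces, graded by the parity of $q$. The category $\mathcal D$ is rigid symmetric monoidal with unit $\mathcal O$. The algebra $A=\operatorname{End}(\mathcal O)$ is supercommutative and local.

Put $H(E)=\operatorname{Hom}(\mathcal O,E)$ and $H'(E)=\operatorname{Hom}(E,\mathcal O)$. Let $\epsilon_0:A\to\mathbb C$ be integration of the component of degree $2n$ against $\omega^n$. By Serre duality, the even pairing
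$$H'(E)\otimes H(E)\to\mathbb C,\qquad f\otimes v\mapsto\epsilon_0(f\circ v)\tag{2.1}$$
is perfect.

Restriction to a point $x\in X$ is a symmetric monoidal functor from $\mathcal D$ to super vector spaces. We will use the following principle.

**(F)** *A morphism between finite sums of shifted vector bundles is invertible if its restriction to every point is invertible.*

Indeed, such a morphism is the sum of a bundle map and of classes of positive sheaf cohomological degree. The latter vanish at points and form a nilpotent ideal.

### 2.2 The Atiyah Lie algebra

Let $p,q:X\times X\to X$ be the projections, $\Delta$ the diagonal and $I$ its ideal sheaf. We use the following results of [Ka, Ma, RoW].

**(A1)** The Atiyah class makes $L=T[-1]$ a Lie algebra in $\mathcal D$. The form $\omega$ is a non-degenerate invariant symmetric form on $L$, with inverse $t\in\operatorname{Ext}^2(\mathcal O,L\otimes L)$. The Atiyah class of any object $E$ is an action $L\otimes E\to E$. These actions are compatible with tensor products, the action on $\mathcal O$ is zero, and every morphism of $\mathcal D$ is equivariant.

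**(A2)** The algebra $U=p_*\mathcal Hom(\mathcal O_\Delta,\mathcal O_\Delta)$ is the universal enveloping algebra of $L$. The map $L\to U$ is adjoint, up to sign, to the class of
$$0\to I/I^2\to\mathcal O_{X\times X}/I^2\to\mathcal O_\Delta\to0,\tag{2.2}$$
and symmetrization is an isomorphism $\Lambda T=\bigoplus_{k=0}^{2n}S^kL\to U$. The action of $U$ on $E=p_*(\mathcal O_\Delta\otimes q^*E)$ through the factor $\mathcal O_\Delta$ extends the action of $L$.

As for any Lie algebra in a $\mathbb Q$-linear tensor category [DM, §1.3.7], $U$ is a Hopf algebra in which $L$ is primitive, and symmetrization is a coalgebra map. We denote the counit by $e$, and we write identities between morphisms in element notation.

The action of $L$ on the object $U$ given by (A1) is the commutator action, because both are derivations extending the bracket. Consequently, every $z\in H(U)$ is central. We write $z_E\in\operatorname{End}(E)$ for its action on $E$.

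The data in (A1) define the weight system $\mathsf{RW}$ on Jacobi diagrams. An uncolored interval contributes a factor $U$, in which its legs are multiplied. On a strand colored by $E$, the legs act on $E$. A diagram of degree $k$ gives a morphism of cohomological degree $2k$. For a fixed colored skeleton this vanishes for large $k$, so $\mathsf{RW}$ applies to infinite series.

### 2.3 Bordisms and surgery diagrams

An object of $\mathsf{Bord}_3^X$ is a closed oriented surface with finitely many signed framed points colored by objects of $\mathcal D$, together with a handlebody filling each component. In formulas, a negative point contributes the dual of its color.

A morphism is a diffeomorphism class of oriented bordisms $W$ containing a colored framed tangle, with an integer *weight* on each component. Let $\widehat W$ be the closed manifold obtained by inserting the handlebodies. To compose weights, choose for each component of $\widehat W$ a connected bounding four-manifold whose signature is the weight. Then glue these manifolds along the handlebodies and take signatures. This is the extension of Walker and Turaev [Tu, Chapter IV], with the weight recorded on each component.

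Every connected object is isomorphic to a standard one, so it suffices to work with these. The standard handlebody of genus $g$ is a neighborhood of a coupon with $g$ loops attached side by side, and with one leg for each marked point.

A *diagram* $D$ of a connected bordism $W$ is a surgery presentation of $\widehat W$ together with the resulting ribbon graph, such that the surgery link has signature equal to the weight. An incoming coupon has its strands on top, and an outgoing coupon has them at the bottom. We need three standard facts [Tu, Chapters II and IV].

**(S1)** Two presentations of the same unweighted bordism are related by isotopies, by slides of arbitrary strands over surgery circles, and by insertion or removal of split $\pm1$-framed surgery unknots.

**(S2)** To glue an outgoing boundary component to an incoming one, place their coupons face to face, delete them and join the strands. The $g$ pairs of loops become $g$ surgery circles. If both coupons belong to the same diagram, also add a $0$-framed surgery circle around all the joined strands.

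The weights in (S2) are correct for the following reason. Gluing along a handlebody attaches one $1$-handle and $g$ $2$-handles to the four-manifold. The additional circle trades the $1$-handle for a $2$-handle, which preserves the signature.

**(S3)** The identity bordism has a diagram whose part between the two coupons is a juxtaposition of $g$ chains and of vertical colored strands. Each chain consists of a cap, a $0$-framed surgery circle and a cup, with consecutive members linked once.

### 2.4 A brief review of the Kontsevich integral

Let $\hat Z$ be the Kontsevich integral of parenthesized framed oriented tangles, for an even rational associator. Let $\nu$ be its value on the unknot. If some closed components are designated as surgery circles, $\check Z$ denotes $\hat Z$ with one extra factor $\nu$ on each of them.

**(K1)** The invariant $\hat Z$ is a monoidal functor. A crossing contributes $\exp(\pm t/2)$, where $t$ is a chord. The remaining contributions are built from the associator and are trivial for an abelian Lie algebra. The functor extends to ribbon graphs by sending coupons to bare vertices, provided one imposes the *branching relation*: the signed sum over all ways of attaching a given leg next to a vertex is zero [LM, KT].

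**(K2)** Replacing a vertical strand by parallel copies corresponds to the iterated coproduct. Reversing a component corresponds to the antipode [LM].

**(K3)** Let $\tau'$ arise from $\tau$ by sliding a strand over a compatibly oriented surgery circle $C$. Then $\check Z(\tau)$ has an expression as a series of Jacobi diagrams from which $\check Z(\tau')$ is obtained as follows: double $C$, sum over all lifts of its legs, and insert one copy into the sliding strand [LMMO; LMO, §1]. The sliding strand need not be closed [MO].

## 3. The field theory of a holomorphic symplectic manifold

We first evaluate surgery circles, then prove the cutting identity, and finally deduce the gluing law.

### 3.1 Surgery circles

Let $\lambda_0:U\to\mathcal O$ be the projection onto $S^{2n}L$, followed by the sum over all complete contractions with $\omega$. It is even, of degree $-2n$.

Over a point $x$ the bracket of $L$ vanishes, since it is an $\operatorname{Ext}^1$-class between vector bundles. Thus $U_x$ is the Grassmann algebra of $T_xX$. The sum of contractions is the Pfaffian, so $\lambda_0$ restricts to a non-zero multiple of the Berezin integral.

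**Lemma 3.1.**

1. *The form $\lambda_0$ is cyclic and invariant under the antipode.*
2. *We have $u_{(1)}\lambda_0(u_{(2)})=\lambda_0(u)\,1$.*
3. *The pairing $(u,u')\mapsto\lambda_0(uu')$ on $U$ is perfect.*

*Proof.* By (A1), $\lambda_0$ is equivariant. Hence it vanishes on commutators with $L$, and it is cyclic because $L$ generates $U$. The antipode acts on $S^kL$ by $(-1)^k$, which completes the proof of (1).

For (2), use that symmetrization is a coalgebra map. The coproduct of $S^kL$ has a component in $U\otimes S^{2n}L$ only if $k=2n$, and that component is $u\mapsto1\otimes u$.

Statement (3) holds for a Grassmann algebra, so it follows from (F). ∎

Put $\lambda=c\lambda_0$, where $c\in A$ is an even unit to be chosen below. Let $\tau$ be a tangle whose components are surgery circles, colored strands or uncolored intervals. We define $J(\tau)$ by applying $\mathsf{RW}$ to $\check Z(\tau)$ and evaluating every surgery circle with $\lambda$. This is well defined because $\lambda$ is cyclic.

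Suppose that $\tau$ has no colored strands, and let $(\ell_{ij})$ be its linking matrix. Assign a vector $y_i$ of $2n$ odd variables to the $i$-th component. By (K1), up to a non-zero scalar,
$$J(\tau)_x=\int\exp\Big(\tfrac12\sum_{i,j}\ell_{ij}\,t(y_i,y_j)\Big),\tag{3.1}$$
where the Berezin integral runs over the variables of the surgery circles.

**Lemma 3.2.** *The morphism $J(\tau)$ does not depend on the orientations of the surgery circles and is invariant under slides over them. The values $\delta_\pm\in A$ of the $\pm1$-framed surgery unknots are even units.*

*Proof.* Independence of orientations follows from (K2) and Lemma 3.1(1). By (K3), a slide replaces a factor $\lambda(u)$ by $\lambda(u_{(2)})$ and inserts $u_{(1)}$ into the sliding strand. By Lemma 3.1(2), this changes nothing.

By (3.1), the scalar part of $\delta_\pm$ is a non-zero multiple of $\int t(y,y)^n\,dy$. This is non-zero because $t$ is non-degenerate. ∎

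The product $\delta_+\delta_-$ is $c^2$ times a fixed even unit, and even units of $A$ have square roots. We now choose $c$ such that $\delta_+\delta_-=1$, and we put $\delta=\delta_+$.

### 3.2 The cutting identity

Let $K\in H(U)$ be the value of $J$ on a vertical uncolored strand encircled by a $0$-framed surgery circle.

**Proposition 3.3 (Cutting identity).** *There is an even unit $a\in A$ such that the form $\epsilon=\epsilon_0(a\,\cdot)$ has the following property. For every object $E$ of $\mathcal D$,*
$$K_E=\sum_i v_i\circ f_i,$$
*where $(v_i)$ is a homogeneous basis of $H(E)$ and $(f_i)$ is the basis of $H'(E)$ with $\epsilon(f_i\circ v_j)=\delta_{ij}$.*

*Proof.* Call $z\in H(U)$ a *cointegral* if the morphism $L\to U$, $l\mapsto lz$, is zero. Then $uz=e(u)z$, and hence $\lambda_0(uz)=e(u)\lambda_0(z)$. By Lemma 3.1(3), a cointegral is therefore determined by $\lambda_0(z)\in A$. We construct two cointegrals and compare them.

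*Step 1: The topological cointegral.* Take two vertical uncolored strands, with a $0$-framed surgery circle around the first. Sliding the second strand over the circle inserts a double crossing of the two strands. Lemma 3.2 gives
$$(K\otimes1)\exp(\pm t)=K\otimes1\qquad\text{in }H(U\otimes U).$$
The element $t$ is nilpotent for degree reasons, so $\exp(\pm t)-1$ is $t$ times a unit. Thus $(K\otimes1)t=0$. Project the second factor onto $L$ and contract with $\omega$. Since $K$ is central, this shows that $K$ is a cointegral.

By (3.1), $K_x$ is a non-zero multiple of $\int\exp(\pm t(y,y'))\,dy'$, which generates the top exterior power. Hence $\lambda_0(K)$ is an even unit.

*Step 2: The geometric cointegral.* The diagonal has codimension $2n$ and normal bundle $T$. The local Koszul resolution gives
$$\operatorname{Ext}^{2n}_{X\times X}(\mathcal O_\Delta,\mathcal O_{X\times X})=H^0(X,\Lambda^{2n}T).$$
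Let $\gamma$ correspond to a nowhere vanishing section, and let $r:\mathcal O_{X\times X}\to\mathcal O_\Delta$ be restriction. Put
$$\Gamma=r\circ\gamma\in\operatorname{Ext}^{2n}_{X\times X}(\mathcal O_\Delta,\mathcal O_\Delta)\subset H(U).$$
The map $r$ lifts to $\mathcal O_{X\times X}/I^2$, so its composite with the class of (2.2) vanishes. By (A2), $\Gamma$ is a cointegral.

*Step 3: The action of $\Gamma$.* We have $p_*q^*E=H(E)\otimes\mathcal O$. By (A2), $\Gamma_E$ is therefore the composite
$$E\xrightarrow{\ \eta_E\ }H(E)\otimes\mathcal O\longrightarrow E.$$
Here $\eta$ is the natural transformation of degree $2n$ induced by $\gamma$, and the second map, induced by $r$, is evaluation.

Write $\eta_E=\sum_iv_i\otimes g_i$ with $g_i\in H'(E)$. Naturality with respect to a morphism $v:\mathcal O\to E$ gives
$$\sum_iv_i\,\epsilon_0(g_i\circ v)=v\circ\mu,\qquad\mu=(\mathrm{id}\otimes\epsilon_0)(\eta_{\mathcal O})\in A.$$
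The element $\mu$ has degree zero, so it is a scalar. It follows that $g_i=\mu f_i^0$, where $(f_i^0)$ is dual to $(v_i)$ under (2.1). Hence
$$\Gamma_E=\mu\sum_iv_i\circ f_i^0.\tag{3.2}$$

For a skyscraper sheaf $E=\mathbb C_x$, the morphism $\Gamma_E$ is the restriction of $r\circ\gamma$ to $X\times\{x\}$. It is thus the image of a generator under
$$\operatorname{Ext}^{2n}(\mathbb C_x,\mathcal O)\to\operatorname{Ext}^{2n}(\mathbb C_x,\mathbb C_x).$$
This map is an isomorphism by the Koszul resolution. Therefore $\mu\neq0$ and $\Gamma\neq0$.

*Step 4: Comparison.* The element $\lambda_0(\Gamma)$ has degree zero. It is non-zero, since it determines the non-zero cointegral $\Gamma$. Put $b=\lambda_0(K)/\lambda_0(\Gamma)$, an even unit. The cointegrals $K$ and $b\Gamma$ have the same image under $\lambda_0$, so they agree. By (3.2), the assertion holds with $a=(\mu b)^{-1}$ and $f_i=\mu bf_i^0$. ∎

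We fix this form $\epsilon$. Composed with the categorical trace $\operatorname{tr}:\operatorname{End}(E)\to A$, it is a non-degenerate modified trace on the whole of $\mathcal D$.

### 3.3 Gluing

For a connected standard surface $\Sigma$ of genus $g$ with colors $E_1,\dots,E_m$, put
$$E_\Sigma=U^{\otimes g}\otimes E_1\otimes\dots\otimes E_m,\qquad Z_X(\Sigma)=H(E_\Sigma).$$
We identify the dual of $Z_X(\Sigma)$ with $H'(E_\Sigma)$ through $\epsilon$. The series $\nu$ gives a central unit in $H(U)$, so
$$\beta(u,u')=\lambda(\nu uu')$$
is a perfect pairing on $U$.

Let $D$ be a diagram with incoming surfaces $\Sigma_i$ and outgoing surfaces $\Sigma'_j$. Consider a Jacobi diagram on $D$, and delete the coupons. Every loop becomes an uncolored interval and contributes a factor $U$. For a loop at an incoming coupon, turn this factor into an input by means of $\beta$. After evaluating the surgery circles with $\lambda$, we obtain a morphism
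$$\bigotimes_iE_{\Sigma_i}\to\bigotimes_jE_{\Sigma'_j}.$$
Compose it with *labels* $v_i\in H(E_{\Sigma_i})$ and $f_j\in H'(E_{\Sigma'_j})$ to obtain an element of $A$.

This evaluation respects the branching relation. Indeed, the signed sum over the attachments of a leg next to a coupon is the action of $L$ on $E_\Sigma$, and the labels are invariant by (A1). Applying the evaluation to $\check Z(D)$ therefore gives an isotopy invariant $\langle D;v,f\rangle\in A$.

**Definition 3.4.** For a connected weighted bordism $W$ with diagram $D$, let
$$Z_X(W):\bigotimes_iZ_X(\Sigma_i)\to\bigotimes_jZ_X(\Sigma'_j)$$
be the even linear map with matrix coefficients $\epsilon\langle D;v,f\rangle$. On disjoint unions, define $Z_X$ by tensor products.

To see that this is independent of $D$, let $\sigma(D)$ be the signature of the surgery link. By (S1), Lemma 3.2 and $\delta_\pm=\delta^{\pm1}$, the element $\delta^{-\sigma(D)}\langle D;v,f\rangle$ is an invariant of the unweighted bordism. The integer $\sigma(D)$ is prescribed by the weight.

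**Proposition 3.5.** *Gluing an outgoing boundary component $\Sigma$ to an incoming copy of $\Sigma$ corresponds under $Z_X$ to contraction over $Z_X(\Sigma)$.*

*Proof.* Fix labels on all other boundary components. After extending scalars by a Grassmann algebra, we may assume that they are even.

Suppose first that the two coupons belong to different diagrams. With these coupons removed, the diagrams evaluate to morphisms $x\in H(E_\Sigma)$ and $y\in H'(E_\Sigma)$. The vector assigned to the first bordism is $x$, and the linear form assigned to the second is $v\mapsto\epsilon(y\circ v)$.

By (S2), each new surgery circle is the union of two intervals, carrying elements $u$ and $u'$, say. It receives an extra factor $\nu$ and is evaluated with $\lambda$, so it contributes $\beta(u,u')$. Colored strands are composed. By (K1), the glued diagram therefore evaluates to $y\circ x$. Its image $\epsilon(y\circ x)$ is the required contraction.

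Now suppose that both coupons belong to one diagram. Place them face to face in a small box. The part outside the box evaluates to an endomorphism $z$ of $E_\Sigma$. Before gluing, the diagram with labels $v$ and $f$ on these two coupons has value $f\circ z\circ v$.

By (S2), gluing replaces the contents of the box by parallel strands with a $0$-framed surgery circle around them. By (K2), this circle inserts the iterated coproduct of $K$, with antipodes according to the orientations. This is the action of $K$ on $E_\Sigma$. The other new circles contribute $\beta$ as before. The glued diagram therefore has value $\operatorname{tr}(K_{E_\Sigma}\circ z)$. By Proposition 3.3,
$$\epsilon\big(\operatorname{tr}(K_{E_\Sigma}\circ z)\big)=\sum_i\epsilon\big(\operatorname{tr}(v_i\circ f_i\circ z)\big)=\sum_i(-1)^{|v_i|}\,\epsilon(f_i\circ z\circ v_i).$$
The right side is the supertrace over $Z_X(\Sigma)$, as required. ∎

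### 3.4 The main result

**Theorem 3.6.** *The assignment $Z_X$ is a symmetric monoidal functor from $\mathsf{Bord}_3^X$ to finite-dimensional complex super vector spaces. It has the properties (1) and (2) stated in the introduction.*

*Proof.* By construction, $Z_X$ respects disjoint unions and permutations of boundary components. Any composition of bordisms can be carried out one surface component at a time, so $Z_X$ respects composition by Proposition 3.5.

In particular, the identity bordism of $\Sigma$ is sent to an idempotent. We must show that this idempotent is invertible. By (S3) and (K1), it is postcomposition with $j^{\otimes g}\otimes\mathrm{id}$, where $j:U\to U$ is obtained through $\beta$ from the value of one chain in $H(U\otimes U)$. By (3.1), the restriction of this value to a point is a non-zero multiple of
$$\int\exp\big(t(y\pm y'',y')\big)\,dy',\qquad\text{hence of}\qquad\prod_{k=1}^{2n}(y_k\pm y''_k).$$
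This is a perfect copairing on the Grassmann algebra, since it pairs each monomial with the complementary one. By (F), $j$ is invertible. Thus $Z_X$ preserves identities.

The formula in (1) follows from $U\cong\Lambda T$. The bordism that defines the product on $Z_X(S^2)$ has a diagram consisting of three bare coupons. Its matrix coefficients are $\epsilon(fvv')$, so the product is that of $A$.

For (2), let $D$ be a surgery link for $M$ whose linking matrix has $\sigma_+$ positive and $\sigma_-$ negative eigenvalues, with $\sigma_+-\sigma_-=s$. By definition [LMO],
$$\Omega_n(M)=\frac{\iota_n\check Z(D)}{(\iota_n\check Z(O_+))^{\sigma_+}(\iota_n\check Z(O_-))^{\sigma_-}}$$
in degrees at most $n$, where $O_\pm$ are the $\pm1$-framed unknots. On diagrams with symmetrized legs, $\iota_n$ keeps the terms with $2n$ legs on each circle, sums over their pairings, and gives a closed loop the value $-2n$ [BGRT].

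Since $L$ has categorical dimension $-2n$, the weight system turns $\iota_n$ into $\lambda_0$. It also annihilates closed diagrams of degree greater than $n$. The link has $\sigma_++\sigma_-+b_1(M)$ components, so
$$\langle D\rangle=\delta_+^{\sigma_+}\delta_-^{\sigma_-}\,c^{\,b_1(M)}\,\mathsf{RW}(\Omega_n(M)).$$
Applying $\epsilon$ gives (2). ∎

## 4. A nilpotent field theory with values in ordinary vector spaces

If $X$ is a complex torus, inversion acts on $H^*(X,(\Lambda T)^{\otimes g})$ as the parity operator. This suggests that gauging inversion removes all odd states. We now give a direct construction based on this observation. It is logically independent of Section 3.

The first ingredient is a twisted version of the theory of Frohman–Nicas [FN] and Donaldson [Do], which violates the gluing law by a scalar. The second ingredient compensates for that scalar.

### 4.1 Two theories with opposite defects

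Let $\mathbb E=\mathbb C/\mathbb Z[i]$. For a compact manifold $N$ with a principal $\{\pm1\}$-bundle $a$, put
$$G^k(N)=H^k(N;\mathbb E_a).$$
This is a compact complex Lie group with Lie algebra $H^k(N;\mathbb C_a)$, so it is canonically oriented. We call a connected $N$ *twisted* if $a$ is non-trivial.

For a compact complex Lie group $G$, we regard $H_*(G)=H_*(G;\mathbb Q)$ as a super vector space. Intersection with the diagonal is a perfect even supersymmetric pairing on it, whose copairing is the class of the diagonal.

For a closed connected oriented surface $\Sigma$ with a bundle, put
$$F(\Sigma)=H_*(G^1(\Sigma)),\qquad B(\Sigma)=\begin{cases}H_*(G^0(\Sigma))\cong H_*(\mathbb E)&\text{if $\Sigma$ is untwisted,}\\ \mathbb Q^{16}&\text{if $\Sigma$ is twisted.}\end{cases}$$
The space $\mathbb Q^{16}$ is even, has a basis $e_1,\dots,e_{16}$ with $\langle e_j,e_k\rangle=4\delta_{jk}$, and carries the trivial action of all isomorphisms.

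Let $W$ be a compact connected oriented three-manifold with a bundle and with boundary components $\Sigma_i$. We define even vectors $F(W)\in\bigotimes_iF(\Sigma_i)$ and $B(W)\in\bigotimes_iB(\Sigma_i)$ as follows.

- $F(W)$ is the image of the fundamental class of $G^1(W)$ under restriction.
- If $W$ is untwisted, $B(W)$ is the image of the fundamental class of $G^0(W)$.
- If $W$ is twisted, $B(W)=\frac14\sum_{j=1}^{16}\bigotimes_ib_{ij}$. Here $b_{ij}=e_j$ if $\Sigma_i$ is twisted, and $b_{ij}$ is the class of a point otherwise.

For closed $W$ these are scalars, with classes of positive dimension contributing zero. For disconnected $W$ we take tensor products. Both $F$ and $B$ send cylinders to copairings.

Now let a connected $W$ arise from $W'$ by gluing two copies of a connected surface $\Sigma$, together with their bundles. Denote contraction over $\Sigma$ by $\operatorname{con}$. There is a Mayer–Vietoris sequence
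$$G^0(W')\xrightarrow{\varphi_0}G^0(\Sigma)\to G^1(W)\to G^1(W')\xrightarrow{\varphi_1}G^1(\Sigma),$$
in which $\varphi_k$ is the difference of the two restrictions. Put $C=\operatorname{coker}\varphi_0$, and recall that $|C|=0$ if $C$ is infinite.

**Lemma 4.1.** *We have $F(W)=|C|\cdot\operatorname{con}F(W')$.*

*Proof.* Suppose that $\varphi_1$ is a submersion. Then $\operatorname{con}F(W')$ is the image of the fundamental class of $\ker\varphi_1$. The map $G^1(W)\to\ker\varphi_1$ is surjective with kernel $C$, which gives the formula.

Suppose that $\varphi_1$ is not a submersion. Its image then has positive codimension and misses some point near $0$. Hence $\operatorname{con}F(W')=0$.

By Poincaré–Lefschetz duality with coefficients in $\mathbb C_a$, the image of $G^1(N)$ in $G^1(\partial N)$ has half the dimension of $G^1(\partial N)$, for both $N=W$ and $N=W'$. Therefore
$$\dim G^1(W)\ \geq\ \dim\ker\varphi_1\ >\ \dim G^1(W')-\dim G^1(\Sigma)\ \geq\ \tfrac12\dim G^1(\partial W).$$
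So the restriction of $G^1(W)$ to the boundary has a kernel of positive dimension, and $F(W)=0$ as well. ∎

**Lemma 4.2.** *We have $\operatorname{con}B(W')=|C|\cdot B(W)$.*

*Proof.* For connected $N$, the group $G^0(N)$ is the two-torsion subgroup $\mathbb E[2]$ if $N$ is twisted, and it is isomorphic to $\mathbb E$ otherwise.

Let $\Sigma$ be twisted. If $W'$ has two components, then $C$ is trivial, and the coefficient in the contraction is $\frac14\cdot4\cdot\frac14=\frac14$. If $W'$ is connected, then $\varphi_0=0$ and $|C|=4$, and the coefficient is $\frac14\cdot4=1$. The formula holds in both cases.

Let $\Sigma$ be untwisted. There are four cases.

1. *Both copies of $\Sigma$ lie on twisted components of $W'$.* Then $C$ is infinite. The contraction vanishes because two points of $\mathbb E$ have intersection number zero.
2. *$W'$ has two components, and at least one is untwisted.* Then $C$ is trivial. Contracting two diagonals gives a diagonal, and contracting a diagonal with a point gives a point. So the contraction is $B(W)$.
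3. *$W'$ is connected and $W$ is untwisted.* Then $\varphi_0=0$ and $C$ is infinite. The contraction is $\chi(\mathbb E)=0$ times the class of a point.
4. *$W'$ is connected and untwisted, and $W$ is twisted.* Then $\varphi_0$ is multiplication by $\pm2$, so $C$ is trivial. The contraction is $|\mathbb E[2]|=4$ times the class of a point. All boundary components of $W$ are untwisted, so $B(W)$ is $\frac{16}{4}=4$ times this class as well. ∎

### 4.2 Summing over bundles

**Theorem 4.3.** *There is an oriented three-dimensional topological field theory $Z$ with values in finite-dimensional rational vector spaces that has the properties stated in the introduction.*

*Proof.* Put $Y=F\otimes B$. By Lemmas 4.1 and 4.2,
$$\operatorname{con}Y(W')=\operatorname{con}F(W')\otimes|C|\,B(W)=Y(W).$$
Thus $Y$ satisfies the gluing law for manifolds with bundles. We apply the usual sum over bundles [FQ, SW]. For connected $\Sigma$ and $W$, put
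$$Z(\Sigma)=\bigoplus_{[a]}Y(\Sigma,a)^{\{\pm1\}},\qquad Z(W)=\frac12\sum_{[a]}\Pi\,Y(W,a).$$
Here $\Pi$ projects each boundary factor onto the invariants under the bundle automorphism $-1$. The pairing on $Z(\Sigma)$ is twice the one inherited from $Y$, so cylinders again give copairings.

To check gluing, take a bundle on $W'$ whose two restrictions to $\Sigma$ are isomorphic. It can be glued in two ways. Contraction with the doubled pairing on invariants is the sum over both. If $W'$ is connected, the two resulting bundles are non-isomorphic. If $W'$ has two components, they are isomorphic, and the factor $2$ turns $\frac14$ into $\frac12$. In both cases $\operatorname{con}Z(W')=Z(W)$. Hence $Z$ defines a symmetric monoidal functor to super vector spaces.

We claim that its state spaces are purely even. The automorphism $-1$ acts on $G^k(\Sigma)$ by inversion. The component group of $G^1(\Sigma)$ is the torsion subgroup of $H^2(\Sigma;\mathbb Z_a)^2$, which is annihilated by $2$. Inversion therefore preserves every component and acts on $H_j$ by $(-1)^j$. So $-1$ acts as the parity operator on $F(\Sigma)$, and likewise on $B(\Sigma)$. This proves the claim.

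For closed $M$, the scalar $B(M,a)$ is $0$ if $a$ is trivial and $4$ otherwise. Moreover,
$$F(M,a)=|H^1(M;\mathbb E_a)|=|H_1(M;\mathbb Z_a)|^2.$$
This gives the formula for $Z(M)$.

The algebra $Z(S^2)$ is $H_{\mathrm{even}}(\mathbb E)$ with a non-zero multiple of the intersection product. It is isomorphic to $\mathbb Q[x]/(x^2)$.

Finally, let $\gamma\subset\Sigma$ be an essential simple closed curve. If $\gamma$ is non-separating, take $a$ trivial. If it is separating, take $a$ non-trivial on both sides. In both cases $[\gamma]\neq0$ in $H_1(\Sigma;\mathbb Q_a)$, in the second case by Mayer–Vietoris. The Dehn twist preserves $a$ and acts on $V=H^1(\Sigma;\mathbb Q_a)$ by a non-trivial transvection. The space $Z(\Sigma)$ contains an invariant copy of $\Lambda^2(V\oplus V)$, hence of $V\otimes V$, on which this transvection has infinite order. ∎

**Example 4.4.** For $g\geq2$, each of the $2^{2g}$ summands of $Z(\Sigma_g)$ has dimension $2^{4g+1}$. On $\Sigma_g\times S^1$, only the $2^{2g}$ bundles that are non-trivial along $S^1$ contribute, and each has twisted first homology of order $2^{2g}$. Both counts give $2^{6g+1}$, as the gluing law requires.

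**Remark 4.5.** The complexification of $Z$ is not a direct sum of Reshetikhin–Turaev theories, since these assign a semisimple algebra to $S^2$.

## 5. Applications

We return to the theories $Z_X$.

### 5.1 The Casson–Walker–Lescop invariant

Let $\lambda_{\mathrm{CWL}}$ be the Casson–Walker–Lescop invariant, normalized by $\lambda_{\mathrm{CWL}}(T^3)=1$. Its relation to the sigma model of a K3 surface was predicted in [RW].

**Corollary 5.1.** *Let $X$ be a K3 surface and $M$ a closed connected oriented three-manifold. Up to fourth roots of unity,*
$$Z_X(M,s)=24\,\lambda_{\mathrm{CWL}}(M)\qquad\text{if }b_1(M)>0,$$
$$Z_X(M,0)-Z_X(S^3,0)=24\,\lambda_{\mathrm{CWL}}(M)\qquad\text{if }H_1(M;\mathbb Z)=0.$$

*Proof.* By [LMMO, LMO],
$$\Omega_1(M)=|H_1(M;\mathbb Z)|\pm\tfrac12\lambda_{\mathrm{CWL}}(M)\,\theta,$$
where $\theta$ is the theta graph and the sign depends only on $b_1(M)$. The constant terms of $\iota_1\check Z(O_\pm)$ are $\mp1$, so the scalar parts of $c$ and $\delta$ are $\pm i$. The class $\mathsf{RW}(\theta)$ has top degree in $A$.

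Theorem 3.6 now gives both formulas with $24$ replaced by $\frac12\epsilon(\mathsf{RW}(\theta))$. To determine this constant, take $M=T^3$. For a suitable weight, the gluing law gives
$$Z_X(T^3)=\operatorname{sdim}H^*(X,\Lambda T)=\chi(X)=24.\qquad∎$$

For example, $\lambda_{\mathrm{CWL}}(S^1\times S^2)=-\frac1{12}$, in agreement with $\dim Z_X(S^2)=2$.

### 5.2 Modular invariant traces

Let $S$ be a compact connected oriented surface with non-empty boundary. For finite sets $P,Q$ of colored points in $S$, let $\Sigma_{P,Q}$ be the boundary of the handlebody $S\times[0,1]$, with $P$ at the bottom and $Q$ on top. Write $E_P$ for the tensor product of the colors of $P$. By Theorem 3.6,
$$Z_X(\Sigma_{P,Q})\cong\operatorname{Ext}^*\big(E_P,\,U^{\otimes b_1(S)}\otimes E_Q\big).$$
Here $U^{\otimes b_1(S)}$ takes the place of the moduli algebra in [BW].

**Corollary 5.2.** *These spaces are the morphism spaces of a category enriched in super vector spaces. It carries a cyclic non-degenerate trace that is defined on all objects and is invariant under orientation-preserving diffeomorphisms of $S$.*

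*Proof.* Composition is given by the complement in $S\times[0,1]$ of two smaller stacked copies of $S\times[0,1]$, with vertical strands. The identity of $P$ and the trace on its endomorphisms are given by $S\times[0,1]$, read as a bordism to or from $\Sigma_{P,P}$. These bordisms and their composites all have weight zero, realized by the four-manifold $S\times D^2$. Associativity and unitality follow from the functoriality of $Z_X$.

The trace of a composite is given by the complement of two thickened pages in the open book $\partial(S\times D^2)$. A rotation exchanges the pages, which proves cyclicity. The complement is a cylinder on $\Sigma_{P,Q}$, which proves non-degeneracy. Finally, a diffeomorphism of $S$ extends over all of these manifolds, which proves invariance. ∎

## References

- [At] M. Atiyah, *Topological quantum field theories*, Publ. Math. IHÉS 68 (1988).
- [BCR] I. Brunner, N. Carqueville, D. Roggenkamp, *Truncated affine Rozansky–Witten models as extended TQFTs*, Comm. Math. Phys. 400 (2023).
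- [BGRT] D. Bar-Natan, S. Garoufalidis, L. Rozansky, D. Thurston, *The Århus integral of rational homology 3-spheres III*, Selecta Math. 10 (2004).
- [BW] J. Becerra, L. Woike, *Pivotal module categories, factorization homology and modular invariant modified traces*, arXiv preprint (2025).
- [DGGPR] M. De Renzi, A. Gainutdinov, N. Geer, B. Patureau-Mirand, I. Runkel, *3-dimensional TQFTs from non-semisimple modular categories*, Selecta Math. 28 (2022).
- [DGP] M. De Renzi, N. Geer, B. Patureau-Mirand, *Renormalized Hennings invariants and 2+1-TQFTs*, Comm. Math. Phys. 362 (2018).
- [DM] P. Deligne, J. Morgan, *Notes on supersymmetry*, in: Quantum Fields and Strings, AMS (1999).
- [Do] S. Donaldson, *Topological field theories and formulae of Casson and Meng–Taubes*, Geom. Topol. Monogr. 2 (1999).
- [FN] C. Frohman, A. Nicas, *The Alexander polynomial via topological quantum field theory*, CMS Conf. Proc. 12.
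- [FQ] D. Freed, F. Quinn, *Chern–Simons theory with finite gauge group*, Comm. Math. Phys. 156 (1993).
- [HT] N. Habegger, G. Thompson, *The universal perturbative quantum 3-manifold invariant, Rozansky–Witten invariants, and the generalized Casson invariant*, Acta Math. Vietnam. 33 (2008).
- [Ka] M. Kapranov, *Rozansky–Witten invariants via Atiyah classes*, Compositio Math. 115 (1999).
- [Ke] T. Kerler, *On the connectivity of cobordisms and half-projective TQFT's*, Comm. Math. Phys. 198 (1998).
- [KL] T. Kerler, V. Lyubashenko, *Non-Semisimple Topological Quantum Field Theories for 3-Manifolds with Corners*, Lecture Notes in Math. 1765 (2001).
- [Ko] M. Kontsevich, *Rozansky–Witten invariants via formal geometry*, Compositio Math. 115 (1999).
- [KT] C. Kassel, V. Turaev, *Chord diagram invariants of tangles and graphs*, Duke Math. J. 92 (1998).
- [LM] T. Le, J. Murakami, *The universal Vassiliev–Kontsevich invariant for framed oriented links*, Compositio Math. 102 (1996); *Parallel version of the universal Vassiliev–Kontsevich invariant*, J. Pure Appl. Algebra 121 (1997).
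- [LMMO] T. Le, H. Murakami, J. Murakami, T. Ohtsuki, *A three-manifold invariant via the Kontsevich integral*, Osaka J. Math. 36 (1999).
- [LMO] T. Le, J. Murakami, T. Ohtsuki, *On a universal perturbative invariant of 3-manifolds*, Topology 37 (1998).
- [Ma] N. Markarian, *The Atiyah class, Hochschild cohomology and the Riemann–Roch theorem*, J. London Math. Soc. 79 (2009).
- [MO] J. Murakami, T. Ohtsuki, *Topological quantum field theory for the universal quantum invariant*, Comm. Math. Phys. 188 (1997).
- [RoW] J. Roberts, S. Willerton, *On the Rozansky–Witten weight systems*, Algebr. Geom. Topol. 10 (2010).
- [RW] L. Rozansky, E. Witten, *Hyper-Kähler geometry and invariants of three-manifolds*, Selecta Math. 3 (1997).
- [Sa] J. Sawon, *Topological quantum field theory and hyperkähler geometry*, Turkish J. Math. 25 (2001).
- [Sw] S. Sawin, *Direct sum decompositions and indecomposable TQFTs*, J. Math. Phys. 36 (1995).
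- [SW] C. Schweigert, L. Woike, *Orbifold construction for topological field theories*, J. Pure Appl. Algebra 223 (2019).
- [Tu] V. Turaev, *Quantum Invariants of Knots and 3-Manifolds*, de Gruyter (1994).
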